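\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The linearization of Gevrey circle diffeomorphisms]{The $\nu$-Brjuno cocycle and the optimal arithmetic condition for the linearization of Gevrey circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
After the work of Herman, Yoccoz determined the rotation numbers for which every smooth circle diffeomorphism is smoothly linearizable, and those for which every analytic one is analytically linearizable. In this paper, we solve the corresponding problem in each Gevrey class of order $s>1$. The optimal condition is expressed by a Brjuno-type function with exponent $\nu=1/s$, in which the sum is replaced by a supremum. When the condition holds, every Gevrey diffeomorphism is conjugate to the rotation in the same Gevrey class. When it fails, there is a Gevrey diffeomorphism whose invariant measure is singular.

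Moreover, we show that the condition depends on $s$, that it is strictly stronger than the condition for the local problem, and that it neither implies nor follows from the $\nu$-Brjuno condition.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha\in\R\setminus\Q$ have partial quotients $a_n$ and convergents $p_n/q_n$. We put $\alpha_0=\{\alpha\}$, $\alpha_{n+1}=\{1/\alpha_n\}$, $\beta_{-1}=1$ and $\beta_n=\alpha_0\cdots\alpha_n$. For $n\ge0$ one has
\begin{equation}\label{eq:cf}
q_n\alpha-p_n=(-1)^n\beta_n,\qquad \tfrac12<q_n\beta_{n-1}\le1,\qquad \alpha_n\alpha_{n+1}\le\tfrac12,\qquad q_{n+2}\ge2q_n .
\end{equation}
By a \emph{circle diffeomorphism} we mean an increasing diffeomorphism $f$ of $\R$ with $f(x+1)=f(x)+1$. If $f$ is $C^2$ and has rotation number $\alpha$, Denjoy's theorem gives a circle homeomorphism $h$ such that $f\circ h=h\circ R_\alpha$, where $R_\alpha(x)=x+\alpha$. This \emph{linearization} is unique up to precomposition with a rotation. The \emph{global conjugacy problem} asks for which $\alpha$ the linearization of every $f$ in a given regularity class belongs to that class. In the \emph{local} problem one assumes, following Arnold \cite{Arn61}, that $f$ is close to $R_\alpha$.

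Herman \cite{Her79} proved the first global theorem, and Yoccoz \cite{Yoc84} showed that in the class $C^\infty$ the answer is the set of Diophantine numbers. See \cite{KO89,KT09} for finite smoothness. In the analytic class both problems were solved by Yoccoz \cite{Yoc02} in terms of the \emph{Brjuno function} $B(\alpha)=\sum_{n\ge0}\beta_{n-1}\log\alpha_n^{-1}$. The optimal local condition is $B(\alpha)<\infty$. The optimal global condition $\HH$ is stronger. It requires that certain recursively defined numbers, which measure the width of analyticity of the renormalizations of $f$, eventually exceed $B(\alpha_n)$.

We will solve the global problem in the Gevrey classes, which lie between these two cases. In the following subsections we recall what is known about these classes and state the main theorems.

\subsection{Gevrey classes and the $\nu$-Brjuno functions}
Throughout the paper $s>1$ and $\nu=1/s$. A smooth function $\phi$ is \emph{of class $\G^s$} if on each compact interval $|D^r\phi|\le C^{r+1}r!^s$ for some $C$ and all $r\ge0$. We say that $f$ is \emph{$\G^s$-linearizable} if its linearization is a diffeomorphism of class $\G^s$.

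The search for optimal arithmetic conditions in Gevrey classes appears in the list of problems of Marmi and Yoccoz \cite{MY02}; see \cite{CM00} for formal germs. The results known to us concern local problems. Popov \cite{Pop04} proved a Gevrey KAM theorem for Diophantine frequencies. Bounemoura and F\'ejoz \cite{BF19} and Lopes Dias and Gaiv\~ao \cite{LG19} weakened the hypothesis to a condition which, for one rotation number, is the finiteness of the \emph{$\nu$-Brjuno function}
\begin{equation}\label{eq:Bnu}
B_\nu(\alpha)=\sum_{n\ge0}\beta_{n-1}^\nu\log\alpha_n^{-1},\qquad B_\nu(x)=\log x^{-1}+x^\nu B_\nu(1/x)\ \text{ for }x\in(0,1)\setminus\Q .
\end{equation}
Bounemoura \cite{Bou22} then proved, for vector fields on a torus close to a constant one, that the condition for solving the linearized equation is already sufficient. For one rotation number it reads
\begin{equation}\label{eq:linear}
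\log q_{n+1}=o(q_n^\nu).
\end{equation}

The functional equation in \eqref{eq:Bnu} goes back to Marmi, Moussa and Yoccoz \cite{MMY97}. Lee and Marmi \cite{LM21} regarded the $\nu$-Brjuno functions of several continued fractions as cocycles with automorphic factor $x^\nu$. To compare two of them they used a \emph{jump transformation}, which merges a whole run of steps into one step, weighted by the product of the factors $x^\nu$. A similar merging of steps appears below, when we compare an arithmetic recursion with the renormalizations of a Gevrey diffeomorphism.

\subsection{The global conjugacy problem}
We define the \emph{maximal $\nu$-Brjuno function} by
$$B^*_\nu(\alpha)=\sup_{n\ge0}\ \beta_{n-1}^\nu\log\alpha_n^{-1}.$$
It is $\Z$-periodic and satisfies
\begin{equation}\label{eq:fteq}
B^*_\nu(x)=\max\{\log x^{-1},\ x^\nu B^*_\nu(1/x)\}\quad\text{for }x\in(0,1)\setminus\Q .
\end{equation}
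Given $y_0>0$, let
\begin{equation}\label{eq:rec}
y_{n+1}=y_n\cdot\min\{\alpha_n^{-1},e^{y_n}\}^{\nu},\qquad n\ge0 .
\end{equation}
We denote by $\HH_\nu$ the set of irrational $\alpha$ such that
$$\text{for every }y_0>0\text{ there is }n\ge0\text{ with }\ y_n\ge B^*_\nu(\alpha_n).$$
This definition is modelled on that of Yoccoz's set $\HH$. Our first two theorems say that it is the optimal condition in the class $\G^s$.

\begin{mainthm}\label{main1}
If $\alpha\in\HH_{1/s}$, then every $\G^s$ circle diffeomorphism with rotation number $\alpha$ is $\G^s$-linearizable.
\end{mainthm}

\begin{mainthm}\label{main2}
If $\alpha$ is irrational and $\alpha\notin\HH_{1/s}$, then there is a $\G^s$ circle diffeomorphism with rotation number $\alpha$ whose invariant probability measure is singular with respect to the Lebesgue measure. In particular, it is not $C^1$-conjugate to $R_\alpha$.
\end{mainthm}

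The next theorem compares $\HH_\nu$ with the conditions mentioned above.

\begin{mainthm}\label{main3}
Let $0<\nu<\nu'<1$.
\begin{enumerate}
\item The set $\HH_\nu$ is invariant under $\mathrm{PGL}_2(\Z)$, and its elements satisfy \eqref{eq:linear}. It contains every $\alpha$ such that $\log q_{n+1}\le(\log q_n)^c$ for some $c$ and all large $n$. Thus it contains all Diophantine numbers and some Liouville numbers.
\item $\HH_\nu$ is a proper subset of $\HH_{\nu'}$.
\item There is $\alpha\notin\HH_\nu$ such that $B_\theta(\alpha)<\infty$ for every $\theta>0$.
\item There is $\alpha\in\HH_\nu$ such that $B_\nu(\alpha)=\infty$.
\end{enumerate}
\end{mainthm}

The meaning of \eqref{eq:rec} is the following. Suppose that the $l$th Fourier coefficient of a renormalization of $f$ with rotation number $\alpha_n$ is at most $e^{-y|l|^\nu}$. If $e^{-y}$ is small compared with $\alpha_n$, the next renormalization multiplies $y$ by $\alpha_n^{-\nu}$. Otherwise $y$ only increases to a power of $e^y$. We will treat each run of steps of the first kind as a single step. The constants are then lost once for each run, and the exponential step which ends the run absorbs them.

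The paper is organized as follows. In Section~\ref{sec:arith}, we describe $\HH_\nu$ by means of a jump transformation and prove Theorem~\ref{main3}. Theorem~\ref{main1} is proved in Section~\ref{sec:lin} and Theorem~\ref{main2} in Section~\ref{sec:sing}. Besides the classical theory of Denjoy, the only results that we quote are two $C^3$ estimates from \cite{Yoc84}, stated in Lemma~\ref{le:yoccoz}.

\section{The maximal $\nu$-Brjuno function}\label{sec:arith}

In this section, we characterize the complement of $\HH_\nu$ in a way which is insensitive to constants, and we prove Theorem~\ref{main3}.

The sequence \eqref{eq:rec} is increasing, and it tends to infinity since $\alpha_n\alpha_{n+1}\le1/2$. We call $n$ \emph{resonant} if $y_n<\log\alpha_n^{-1}$. If $y_n\ge B^*_\nu(\alpha_n)$, then by \eqref{eq:fteq} the index $n$ is not resonant and $y_{n+1}=y_n\alpha_n^{-\nu}\ge B^*_\nu(\alpha_{n+1})$. Conversely, if no index $m\ge n$ is resonant, then $y_n(\alpha_n\cdots\alpha_{m-1})^{-\nu}=y_m\ge\log\alpha_m^{-1}$ for all $m\ge n$, that is, $y_n\ge B^*_\nu(\alpha_n)$. Hence $\alpha\notin\HH_\nu$ if and only if, for some $y_0$, there are infinitely many resonant indices.

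We now jump from one resonant index to the next. For $m<n$, let
$$J(m,n)=\frac{\beta_m}{\beta_{n-1}}=(\alpha_{m+1}\cdots\alpha_{n-1})^{-1}\ge1 .$$
For $K>0$, a \emph{$K$-chain} for $\alpha$ is a sequence $(n_k,Y_k)_{k\ge1}$ with $n_1<n_2<\cdots$, $Y_k>0$, $Y_k\to\infty$ and
\begin{equation}\label{eq:chain}
\log\alpha_{n_k}^{-1}\ge Y_k,\qquad Y_{k+1}\ge e^{KY_k}J(n_k,n_{k+1})^\nu\qquad\text{for all }k .
\end{equation}

\begin{prop}\label{pr:chain}
For irrational $\alpha$, the following are equivalent: \textup{(a)} $\alpha\notin\HH_\nu$; \textup{(b)} $\alpha$ has a $K$-chain for some $K>0$; \textup{(c)} $\alpha$ has a $K$-chain for every $K>0$.
\end{prop}

\begin{proof}
Assume (a). Let $n_1<n_2<\cdots$ be all the resonant indices for a suitable $y_0$, and let $Y_k=y_{n_k}$. Then $Y_{k+1}=Y_ke^{\nu Y_k}J(n_k,n_{k+1})^\nu$. Removing the terms with $Y_k<1$, we obtain a $\nu$-chain.

Assume that $(n_k,Y_k)$ is a $K$-chain. It is a $K'$-chain for $K'\le K$. For $K'>K$, put $\theta=K/(2K')$. For large $k$ we have $\theta e^{KY_k}\ge e^{K'\theta Y_k}$, so that a tail of $(n_k,\theta Y_k)$ is a $K'$-chain.

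Finally, let $(n_k,Y_k)$ be a $2$-chain. Since $y_{n+1}\le y_n\alpha_n^{-\nu}$ for all $n$, we can choose $y_0$ so that $y_{n_1}<Y_1$. If $y_{n_k}<Y_k$, then $y_{n_k+1}<Y_ke^{\nu Y_k}<e^{2Y_k}$, and so $y_{n_{k+1}}<e^{2Y_k}J(n_k,n_{k+1})^\nu\le Y_{k+1}$. Thus every $n_k$ is resonant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
We will use $a_{n+1}<\alpha_n^{-1}<a_{n+1}+1$ and the following consequence of $y_n\to\infty$:
\begin{equation}\label{eq:liminf}
\liminf_{n\to\infty}B^*_\nu(\alpha_n)<\infty\quad\Longrightarrow\quad\alpha\in\HH_\nu .
\end{equation}

(1) The existence of a chain depends only on the tail of the continued fraction, which gives the invariance. If $\alpha\in\HH_\nu$, then for each $y_0$ and all large $n$ we have $\log\alpha_n^{-1}\le y_n\le y_0\beta_{n-1}^{-\nu}$. This implies \eqref{eq:linear}.

Suppose that $\log q_{n+1}\le(\log q_n)^c$ for large $n$, with $c\ge1$, and that $\alpha$ has a $1$-chain. Put $L_k=\log q_{n_k}$. For large $k$ we have $Y_k\le L_k^c+1$. By \eqref{eq:cf} and \eqref{eq:chain}, $q_{n_{k+1}}\le2q_{n_k+1}Y_{k+1}^{1/\nu}$. Hence $L_{k+1}\le1+L_k^c+\nu^{-1}\log(L_{k+1}^c+1)$, and so $L_{k+1}\le L_k^{c+1}$ for large $k$. It follows that $\log\log Y_k=O(k)$, which contradicts $Y_{k+1}\ge e^{Y_k}$.

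(2) A chain for the exponent $\nu'$ is a chain for $\nu$, so $\HH_\nu\subset\HH_{\nu'}$. Let $a_{n+1}=\lceil\exp(q_n^\nu)\rceil$ for $n$ in a sequence $m_1<m_2<\cdots$, and $a_{n+1}=1$ otherwise. We choose $m_{j+1}$ so large that $q_{m_{j+1}}^{\nu'-\nu}\ge q_{m_j+1}$. Then \eqref{eq:linear} fails, while $B^*_{\nu'}(\alpha_{m_j+1})\le2+\log3$ by \eqref{eq:cf}. By (1) and \eqref{eq:liminf}, $\alpha\in\HH_{\nu'}\setminus\HH_\nu$.

(3) Let $t_0=1$, $t_{n+1}=e^{t_n}$ and $a_{n+1}=\lceil\exp(t_n^2)\rceil$. Then $(n,t_n)$ is a $1$-chain. On the other hand, $\beta_{n}^\theta\log\alpha_{n+1}^{-1}\le e^{-\theta t_n^2}(e^{2t_n}+\log3)$ is summable.

(4) Let $m_1=0$, $m_{j+1}=m_j+q_{m_j}$, and $a_{n+1}=\lceil\exp(q_n^\nu/q_{m_j})\rceil$ for $m_j\le n<m_{j+1}$. By \eqref{eq:cf}, each of these blocks contributes at least $1/2$ to $B_\nu(\alpha)$, and $B^*_\nu(\alpha_{m_j})\le2+\log3$. We conclude by \eqref{eq:liminf}.
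\end{proof}

\section{The Gevrey linearization}\label{sec:lin}

In this section, we prove Theorem~\ref{main1}. For a circle diffeomorphism $f$ whose rotation number has convergents $p_n/q_n$, we write
$$f_{[n]}=f^{q_n}-p_n,\qquad m_n(x)=|f_{[n]}(x)-x|,\qquad M_n(f)=\max_x m_n(x).$$
If $f$ is $C^2$, then $M_n(f)$ decreases to $0$ by Denjoy's theorem. We say that a circle diffeomorphism $g$ \emph{has width $y$} if the Fourier coefficients of $g-\id$ satisfy $|\hat g(l)|\le e^{-y|l|^\nu}$ for all $l\ne0$. Theorem~\ref{main1} will follow from the next two propositions.

\begin{prop}\label{pr:local}
There are $\kappa>0$ and $y_*\ge1$, depending only on $s$, with the following property. Let $g$ have width $y\ge y_*$ and irrational rotation number $\omega\in(0,1)$, and let $\omega_i$, $\beta_i$ refer to the continued fraction of $\omega$.
\begin{enumerate}
\item If $B^*_\nu(\omega)\le\kappa y$, then $g$ is $\G^s$-linearizable.
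\item Otherwise, let $i$ be the first index such that $\log\omega_i^{-1}>\kappa y\beta_{i-1}^{-\nu}$. Then
$$M_i(g)\le3\exp(-\kappa y\beta_{i-1}^{-\nu}).$$
\end{enumerate}
\end{prop}

\begin{prop}\label{pr:renorm}
Let $f$ be a $\G^s$ circle diffeomorphism with irrational rotation number $\alpha$. For every large $n$ there is a circle diffeomorphism $g$ with rotation number $\alpha_{n+1}$ such that:
\begin{enumerate}
\item $g$ has width $M_n(f)^{-\nu/6}$;
\item if $g$ is $\G^s$-linearizable, then so is $f$;
\item $M_{n+1+i}(f)\le M_i(g)$ for all $i\ge0$.
\end{enumerate}
\end{prop}

\subsection{Diffeomorphisms close to a rotation}
We use Moser's method of analytic approximation \cite{Mos66}, adapted to Gevrey classes in \cite{Pop04}. The first assertion of Proposition~\ref{pr:local} is a quantitative analogue of the theorem of \cite{Bou22}. For the global problem we also need the second assertion, which describes what happens when the iteration stops.

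\begin{proof}[Proof of Proposition~\ref{pr:local}]
For $j\ge0$, put
$$Z_j=2^{j\nu}y,\qquad w_j=\frac{Z_j}{8\pi2^j},\qquad L=\frac{8\pi}{1-2^{\nu-1}},\qquad\gamma=\frac{2-2^\nu}{32},\qquad\kappa=\frac\gamma{4L}.$$
Then $w_j-w_{j+1}=Z_j/(L2^j)$ and $2^j\le Z_j^s$. We write $|\cdot|_w$ for the supremum on the strip $|\im z|\le w$. The letter $P$ denotes quantities bounded by $CZ_j^C$, where $C$ depends only on $s$. We take $y_*$ large enough for the inequalities below.

Let $g_j(z)=z+\sum_{|l|<2^j}\hat g(l)e^{2\pi ilz}$. For $0<|l|<2^j$ we have $4\pi|l|w_j\le y|l|^\nu/2$. Therefore
\begin{equation}\label{eq:gj}
|D^2g_j|_{2w_j}\le1,\qquad|g_{j+1}-g_j|_{2w_{j+1}}\le e^{-Z_j/3},\qquad|g-g_j|_0\le e^{-Z_j/3}.
\end{equation}
We look for maps $h_j$, with $h_j-\id$ a real trigonometric polynomial, such that $e_j=g_j\circ h_j-h_j\circ R_\omega$ satisfies
\begin{equation}\label{eq:Pj}
|Dh_j-1|_{w_j}\le\sum_{j'<j}e^{-Z_{j'}/16}\le\frac12,\qquad|e_j|_{w_j}\le e^{-Z_j/8}.
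\end{equation}
Since $h_j^{-1}gh_j$ has rotation number $\omega$, it agrees with $R_\omega$ at some real point. Thus, as soon as $h_j$ is a circle diffeomorphism,
\begin{equation}\label{eq:zero}
\min_{x\in\R}|e_j(x)|\le e^{-Z_j/3}.
\end{equation}
For $h_0=\id$ the function $e_0$ is constant, so \eqref{eq:Pj} holds for $j=0$.

Suppose that \eqref{eq:Pj} holds for $j$ and that
\begin{equation}\label{eq:div}
\dist(l\omega,\Z)\ge e^{-\gamma Z_j}\qquad\text{for }0<|l|<L2^j .
\end{equation}
We define
$$v=\frac{e_j}{Dh_j\circ R_\omega},\qquad u(z)=\sum_{0<|l|<L2^j}\frac{\hat v(l)\,e^{2\pi ilz}}{e^{2\pi il\omega}-1},\qquad\Delta=u\,Dh_j,\qquad h_{j+1}=h_j+\Delta .$$
Then $|u|_{w_j}\le Pe^{(\gamma-1/8)Z_j}$. By Cauchy's estimate and $\gamma<1/32$, both $|\Delta|_{w_j}$ and $|D\Delta|_{w_{j+1}}$ are at most $e^{-Z_j/16}$. This gives the first part of \eqref{eq:Pj} for $j+1$. In particular, $h_j$ and $h_{j+1}$ map $|\im z|\le w_{j+1}$ into $|\im z|\le2w_{j+1}$.

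Let $v^*$ be the sum of the Fourier modes of $v$ with $|l|\ge L2^j$, so that $|v^*|_{w_{j+1}}\le Pe^{-Z_j}$. From $(Dg_j\circ h_j)Dh_j=Dh_j\circ R_\omega+De_j$ we obtain $e_{j+1}=\hat v(0)\,Dh_j\circ R_\omega+r_j$, where
$$r_j=v^*\,Dh_j\circ R_\omega+u\,De_j+\big[g_j\circ h_{j+1}-g_j\circ h_j-(Dg_j\circ h_j)\Delta\big]+(g_{j+1}-g_j)\circ h_{j+1}.$$
By \eqref{eq:gj}, $|r_j|_{w_{j+1}}\le Pe^{(2\gamma-1/4)Z_j}$. By \eqref{eq:zero} for $j+1$, the same bound holds for $|\hat v(0)|$, and hence for $|e_{j+1}|_{w_{j+1}}$. Since $1/4-2\gamma>2^\nu/8$, we have proved \eqref{eq:Pj} for $j+1$.

We now examine \eqref{eq:div}. Let $m$ be the index with $q_m<L2^j\le q_{m+1}$. The left-hand side of \eqref{eq:div} is at least $\beta_m=\beta_{m-1}\omega_m$, and $\beta_{m-1}^{-1}<2L2^j$. If $\log\omega_m^{-1}\le\kappa y\beta_{m-1}^{-\nu}$, then
$$\log\beta_m^{-1}\le\log(2LZ_j^s)+2L\kappa Z_j\le\gamma Z_j,$$
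and \eqref{eq:div} holds.

In case (1), the construction therefore never stops. The limit $h$ of the $h_j$ satisfies $g\circ h=h\circ R_\omega$ and $Dh\ge1/2$. Since $w_j^{-1}\le8\pi Z_j^{s-1}$, on the real line we have
$$|D^r(h-\id)|\le r!\sum_j(8\pi Z_j^{s-1})^re^{-Z_j/16}\le C^{r+1}r!^s .$$

In case (2), put $Y=\kappa y\beta_{i-1}^{-\nu}$, and let $j\ge0$ be the least integer with $L2^j>q_i$. The steps before $j$ involve only indices $m<i$, so $h_j$ exists. By \eqref{eq:cf}, $Z_j\ge y\beta_{i-1}^{-\nu}/(2L)\ge64Y$. The map $\bar g=h_j^{-1}gh_j$ satisfies $|\bar g-R_\omega|_0\le4e^{-Z_j/8}$. Thus
$$M_i(\bar g)\le\beta_i+4q_ie^{-Z_j/8}\le e^{-Y}+4LZ_j^se^{-Z_j/8}\le2e^{-Y}.$$
Since $Dh_j\le3/2$, we get $M_i(g)\le3e^{-Y}$.
\end{proof}

\subsection{Majorant series}
A \emph{weight} is a nondecreasing sequence $(\mu_i)_{i\ge1}$ with $\mu_1\ge1$. Let $N_0=1$ and $N_r=\mu_1\cdots\mu_r$. For $\phi$ smooth near $x$ and $t>0$, we define
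$$\phi^\sharp_x(t)=\sum_{r\ge1}\frac{|D^r\phi(x)|}{r!\,N_{r-1}}\,t^r,\qquad|\phi|_{x,t}=|\phi(x)|+\phi^\sharp_x(t),\qquad\|\phi\|_t=\sup_{x\in\R}|\phi|_{x,t}.$$
These quantities decrease when the weight increases. For the weight $\mu_i=i^{s-1}$, a periodic or compactly supported function is of class $\G^s$ exactly when $\|\phi\|_t<\infty$ for some $t$. If it is of class $\G^{s'}$ with $s'<s$, then $\|\phi\|_t<\infty$ for all $t$. The following lemma is a form of Cauchy's method of majorants. Its proof is given in Appendix~\ref{ap:maj}.

\begin{lem}\label{le:maj}
For every weight, the following statements hold.
\begin{enumerate}
\item $(\phi\circ\psi)^\sharp_x(t)\le\phi^\sharp_{\psi(x)}(\psi^\sharp_x(t))$. In particular, if $\|\psi-\id\|_t\le\rho$, then $\|\phi\circ\psi-\id\|_t\le\rho+\|\phi-\id\|_{t+\rho}$.
\item $|\phi\psi|_{x,t}\le|\phi|_{x,t}\,|\psi|_{x,t}$.
\item If $(\psi-\id)^\sharp_x(t)\le\rho<t$, then $(\psi^{-1}-\id)^\sharp_{\psi(x)}(t-\rho)\le\rho$.
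\end{enumerate}
\end{lem}

\subsection{Renormalization}
In this subsection, the weight is $\mu_i=i^{s-1}$, and the constants $c,C>0$ depend only on $f$ and $s$. We recall the following estimates. The first line comes from Denjoy's distortion argument, and the second one is proved by Yoccoz in \cite{Yoc84} using the Schwarzian derivative.

\begin{lem}\label{le:yoccoz}
Let $f$ be a $C^3$ circle diffeomorphism with irrational rotation number, and let $M_n=M_n(f)$. For $n\ge1$, $0\le j\le q_{n+1}$ and $x\in\R$, one has
\begin{gather*}
\sum_{0\le i<q_{n+1}}m_n(f^i(x))\le1,\qquad Df^j(x)\le C\,\frac{m_n(f^j(x))}{m_n(x)},\\
|D\log Df^j(x)|\le C\,\frac{M_n^{1/2}}{m_n(x)},\qquad|\log Df^{q_n}(x)|\le CM_n^{1/2}.
\end{gather*}
\end{lem}

From now on, $f$ is as in Proposition~\ref{pr:renorm}, $n$ is large and $M=M_n(f)$. We first control all the derivatives of the iterates at the points where $m_n$ is close to its maximum.

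\begin{lem}\label{le:iterates}
If $m_n(x)\ge M/2$ and $0\le j\le q_{n+1}$, then $Df^j(x)\le C$ and $(f^j)^\sharp_x(cM^{1/2})\le CM^{1/2}$.
\end{lem}

\begin{proof}
Let $x_j=f^j(x)$, $d_j=Df^j(x)$ and $b_j=\frac12D\log Df^j(x)$. By Lemma~\ref{le:yoccoz},
$$d_j\le C,\qquad\sum_{j<q_{n+1}}d_j^2\le C/M,\qquad|b_j|\le CM^{-1/2}.$$
The M\"obius map $A_j(z)=x_j+d_jz/(1-b_jz)$ has the same $2$-jet at $0$ as $z\mapsto f^j(x+z)$. Let $B_j$ be the M\"obius map with the same $2$-jet as $f$ at $x_j$. Then $A_{j+1}=B_j\circ A_j$. The function $e_j=B_j^{-1}\circ f-\id$ has zero $2$-jet at $x_j$, so Lemma~\ref{le:maj} gives $(e_j)^\sharp_{x_j}(t)\le Ct^3$ for $t\le c$.

Put $\phi_j=A_{j+1}^{-1}\circ f\circ A_j=A_j^{-1}\circ(\id+e_j)\circ A_j$ and $E_j=d_j^{-1}\,e_j\circ A_j$. A direct computation gives
$$\phi_j(z)=z+\frac{(1-b_jz)^2E_j(z)}{1+b_j(1-b_jz)E_j(z)}.$$
For $t\le cM^{1/2}$ we have $(A_j)^\sharp_0(t)\le2d_jt$ and $|E_j|_{0,t}\le Cd_j^2t^3$. Expanding the quotient in a geometric series, we get $(\phi_j)^\sharp_0(t)\le t(1+Cd_j^2t^2)$. We decrease $c$ so that this holds up to $2t_0$, where $t_0=cM^{1/2}$, and so that $4Ct_0^2\sum d_j^2\le\log2$. By induction on $j$, $(\phi_{j-1}\circ\cdots\circ\phi_0)^\sharp_0(t_0)\le2t_0$. Since $f^j(x+z)=A_j\circ\phi_{j-1}\circ\cdots\circ\phi_0(z)$, the lemma follows.
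\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:renorm}]
Choose $x_*$ with $m_n(x_*)=M$, and put
$$\veps=M^{1/6},\qquad\iota(\xi)=x_*+(-1)^n\veps^5\xi,\qquad F=\iota^{-1}\circ f_{[n]}\circ\iota,\qquad\tilde F=\iota^{-1}\circ f_{[n+1]}\circ\iota .$$
We have $F(0)=\veps$ and $|\tilde F-\id|\le\veps$. By Lemma~\ref{le:yoccoz}, $DF$ and $D\tilde F$ are $1+O(\veps^3)$. Hence $m_n\circ\iota\ge M/2$ on $[-2,2]$. On this interval, Lemma~\ref{le:iterates} bounds $F^\sharp_\xi(T)$ and $\tilde F^\sharp_\xi(T)$ by $CT$, where $T=c\veps^{-2}$. At the radius $4$, the terms of order $r\ge2$ therefore contribute at most $CT(4/T)^2$. Writing $F=\id+\veps+u$, we obtain
\begin{equation}\label{eq:FF}
|u|_{\xi,4}\le C\veps^2,\qquad(\tilde F-\id)^\sharp_\xi(4)\le C\veps^2\qquad\text{for }|\xi|\le2 .
\end{equation}

Next, we conjugate $F$ to a translation. Fix a function $\chi$ of class $\G^{s'}$, $1<s'<s$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $F_1=\id+\veps+\chi u$. Then $\|\chi u\|_4\le C\veps^2$, and each orbit of $F_1$ has at most $9/\veps$ points in $[-2,2]$. The sequence $F_1^j(\xi-j\veps)$ is eventually constant, locally uniformly in $\xi$. Its limit $\Psi$ is a diffeomorphism of $\R$ with $\Psi(\xi+\veps)=F_1(\Psi(\xi))$. In Lemma~\ref{le:maj}(1), each visit to $[-2,2]$ contributes at most $C\veps^2$, and the other steps contribute nothing. Thus
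\begin{equation}\label{eq:Psi}
\|\Psi-\id\|_3\le C\veps,\qquad\|\Psi^{-1}-\id\|_2\le C\veps .
\end{equation}
Let $\Gamma(t)=\iota(\Psi(-\veps t))$ for $|t|\le1/(2\veps)$. We have $f_{[n]}(\Gamma(t))=\Gamma(t-1)$ where both sides are defined. Since $f_{[n]}$ has no fixed point, this relation extends $\Gamma$ to a $\G^s$ diffeomorphism of $\R$. As $f_{[n]}$ and $f_{[n+1]}$ commute,
$$g=\Gamma^{-1}\circ f_{[n+1]}\circ\Gamma$$
is a circle diffeomorphism.

Let $h$ be a linearization of $f$, and put $\tilde h(t)=\Gamma^{-1}(h((-1)^{n+1}\beta_nt))$. By \eqref{eq:cf}, $\tilde h$ is a circle homeomorphism with $g\circ\tilde h=\tilde h\circ R_{\alpha_{n+1}}$. This gives the rotation number of $g$ and proves (2). It also shows that $g_{[i]}=\Gamma^{-1}\circ f_{[n+1+i]}\circ\Gamma$, since $\tilde h$ conjugates both maps to the translation by $(-1)^i\beta_{n+1+i}/\beta_n$.

The gaps between the points $j\alpha\bmod1$, $0\le j<q_{n+1}$, are shorter than $2\beta_n$. Hence every point of the circle has the form $f^j(\Gamma(t))$ with $0\le j<q_{n+1}$ and $t\in[0,2]$. Its image by $f_{[n+1+i]}$ is $f^j(\Gamma(g_{[i]}(t)))$, and $g_{[i]}(t)\in[-1,3]$. On $[-1,3]$ we have $|D(f^j\circ\Gamma)|\le CM\le1$ by Lemma~\ref{le:iterates} and \eqref{eq:Psi}. This proves (3).

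For $t\in[0,1]$ we have $g(t)=-\veps^{-1}\,\Psi^{-1}\tilde F\Psi(-\veps t)$. By \eqref{eq:FF}, \eqref{eq:Psi} and Lemma~\ref{le:maj}, $(g-\id)^\sharp_t(1/\veps)\le C$. Thus $|D^r(g-\id)|\le C\veps^rr!^s$ for $r\ge1$. For $l\ne0$, let $z=(|l|/\veps)^\nu$ and $r=\lfloor z\rfloor$. Then
$$|\hat g(l)|\le C\Big(\frac{\veps r^s}{2\pi|l|}\Big)^r\le C(2\pi)^{-r}\le e^{-z}$$
when $\veps$ is small. This proves (1).
\end{proof}

\subsection{Proof of Theorem~\ref{main1}}
Suppose that $f$ is not $\G^s$-linearizable. We construct a chain for $\alpha$, starting from a large integer $n_0$. Given $n_k$, let $g$ be given by Proposition~\ref{pr:renorm} for $n=n_k$. It is not $\G^s$-linearizable, so we are in case (2) of Proposition~\ref{pr:local}. Let $i$ be the corresponding index and $n_{k+1}=n_k+1+i$. The number $\beta_{i-1}$ associated with $\omega=\alpha_{n_k+1}$ is $1/J(n_k,n_{k+1})$. Thus, with
$$Y_{k+1}=\kappa\,M_{n_k}(f)^{-\nu/6}\,J(n_k,n_{k+1})^\nu,$$
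we have $\log\alpha_{n_{k+1}}^{-1}>Y_{k+1}$ and $M_{n_{k+1}}(f)\le3e^{-Y_{k+1}}$. Since $M_n(f)\to0$, we have $Y_k\to\infty$. For large $k$ it follows that $Y_{k+1}\ge e^{\nu Y_k/7}J(n_k,n_{k+1})^\nu$. By Proposition~\ref{pr:chain}, $\alpha\notin\HH_\nu$.\qed

\section{Diffeomorphisms with a singular invariant measure}\label{sec:sing}

In this section, we prove Theorem~\ref{main2} by successive conjugations, in the spirit of Anosov and Katok \cite{AK70} and Herman \cite{Her79}. As in Yoccoz's analytic examples \cite{Yoc02}, the distortion created at one resonance is used to produce the next one. To this end, each perturbation will be supported in an arc on which the previous conjugacy is almost affine and strongly expanding.

We fix $s'\in(1,s)$. A prime, as in $|\phi|'_{x,t}$, indicates that the weight is $(i^{s'-1})$. Unless otherwise stated, the constants depend only on $s$ and $s'$.

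\subsection{A localized resonant perturbation}

\begin{lem}\label{le:step}
There are $t_1\in(0,1/2)$ and $Y_*$ with the following property. Let
$$Y\ge Y_*,\qquad32\le Q\le64Y^s,\qquad0<\lambda\le e^{-Y}.$$
Let $p,q$ be coprime integers with $q\ge4Q$, and let $R(\xi)=\xi+p/Q+\delta$ with $|\delta|\le\lambda/q$. Consider the weight $\mu_i=\max\{Q/Y,i^{s'-1}\}$. Then there are increasing $\G^{s'}$ diffeomorphisms $V,\Phi$ of $\R$, commuting with $\xi\mapsto\xi+q/Q$, such that $\varphi=V\circ\Phi$ and $\eta=R^{-1}\circ\varphi\circ R\circ\varphi^{-1}$ satisfy:
\begin{enumerate}
\item $\|V-\id\|_{t_1}\le e^{-Y/4}$, $\|\eta-\id\|_{t_1}\le e^{-Y/4}$, and $\eta=\id$ outside $[-\frac12,\frac12]+\frac qQ\Z$;
\item $|\varphi-\id|\le2/Q$, and $D\varphi(\xi)\le e^{-Y/4}$ whenever $\dist(Q\xi,\Z)\ge e^{-Y/8}$;
\item for $\zeta(\xi)=\Phi(\lambda\xi)$ and $|\xi|\le1$, both $|\zeta|'_{\xi,1}$ and $|e^{Y/2}D\zeta-1|'_{\xi,1}$ are at most $e^{-Y/4}$.
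\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda=e^{-Y/2}/\lambda\ge e^{Y/2}$, and let $\phi^t$ be the flow of the vector field
$$X(\xi)=\Lambda\cos^2(\pi Q\xi)+\Lambda^{-1}\sin^2(\pi Q\xi).$$
We put $\Phi(t)=\phi^t(0)$, so that $\tan(\pi Q\Phi(t))=\Lambda\tan(\pi Qt)$. The map $\Phi$ fixes the points of $Q^{-1}\Z$ and commutes with the translation by $1/Q$. Therefore
\begin{equation}\label{eq:Phi}
\Phi\circ R\circ\Phi^{-1}=\phi^\delta+\frac pQ,\qquad|\Phi-\id|\le\frac1Q,\qquad D\Phi(t)\le\frac1{\Lambda\sin^2(\pi Qt)}.
\end{equation}
For $|\im\xi|\le Y/(40Q)$ we have $|\lambda X(\xi)|\le e^{-Y/2}e^{2\pi Q|\im\xi|}\le e^{-Y/3}$. Hence $E(\xi,u)=\phi^{\lambda u}(\xi)-\xi$ is holomorphic and satisfies
\begin{equation}\label{eq:E}
|E(\xi,u)|\le3e^{-Y/3}\qquad\text{for }|\im\xi|\le\frac Y{80Q},\ |u|\le3 .
\end{equation}
For complex $|u|\le3$ we have $\zeta(u)=E(0,u)$ and $|e^{Y/2}D\zeta(u)-1|\le|\sin(\pi Q\zeta(u))|^2$. Thus (3) follows from Cauchy's estimates.

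Fix a function $b\ge0$ of class $\G^{s'}$ with integral $1$ and support in $[-\frac18,\frac18]$, and extend it with period $q/Q$. Let
$$w(\xi)=\int_\xi^{\xi+1/Q}b(x)\,dx,\qquad T(\xi)=-\frac\delta\lambda\sum_{j=0}^{q-1}j\,w\Big(\xi+\frac{jp}Q\Big).$$
Since $p$ and $q$ are coprime, $\sum_{j=0}^{q-1}w(\xi+jp/Q)=1$. It follows that
\begin{equation}\label{eq:T}
\lambda T(\xi+p/Q)-\lambda T(\xi)=\delta\,(1-q\,w(\xi)).
\end{equation}
Moreover, $|D^rT|\le\int_{-1/8}^{1/8}|D^rb|$ for $r\ge0$. So $|T|\le1$, and there is a constant $t_0\le1/160$ such that $T^\sharp_\xi(t_0)\le1$ for all $\xi$. We define
$$S_0(\xi)=\xi+\lambda T(\xi),\qquad S(\xi)=\phi^{\lambda T(\xi)}(\xi)=\xi+E(\xi,T(\xi)).$$
Let us expand $E$ in a power series at a real point $(\xi,T(\xi))$. By \eqref{eq:E}, the coefficient of bidegree $(i,j)$ is at most $3e^{-Y/3}(80Q/Y)^i2^{-j}$. For $i\ge1$, the choice of the weight gives $|(\id-\xi)^i|_{\xi,t_0}\le t_0^i(Y/Q)^{i-1}$. By Lemma~\ref{le:maj}(2),
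$$\|S-\id\|_{t_0}\le6(1+Q)e^{-Y/3}.$$
The same bound holds for $\phi^\delta-\id=E(\cdot,\delta/\lambda)$ and for $S_0-\id$. In particular, $S$ and $S_0$ are diffeomorphisms, and by Lemma~\ref{le:maj}(3) their inverses satisfy this bound at the radius $t_0/2$.

Let $V=S_0\circ S^{-1}$ and $t_1=t_0/4$. By \eqref{eq:Phi},
$$\eta=R^{-1}\circ S_0\circ S^{-1}\circ(\phi^\delta+p/Q)\circ S\circ S_0^{-1}.$$
Our norms are invariant under conjugation by translations. Hence $\eta$ is a composition of six maps, each within $CQe^{-Y/3}$ of the identity for $\|\cdot\|_{t_0/2}$. Since $Q\le64Y^s$, the estimates in (1) follow from Lemma~\ref{le:maj}(1). Together with \eqref{eq:Phi} they give (2).

Finally, suppose that $w(\xi)=0$. By \eqref{eq:T}, $S(\xi+p/Q)=\phi^\delta(S(\xi))+p/Q$ and $S_0(\xi+p/Q)=R(S_0(\xi))$. Thus $\eta$ fixes $S_0(\xi)$. As $w$ vanishes outside $[-\frac14,\frac14]+\frac qQ\Z$, the proof is complete.
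\end{proof}

\subsection{Proof of Theorem~\ref{main2}}
Let $K=1+1/(s-s')$. By Proposition~\ref{pr:chain}, $\alpha$ has a $K$-chain $(n_k,Y_k)$. Removing its first terms, we may assume that $Y_1$ is as large as we need and that $\ell_k:=64\beta_{n_k}\le1/4$ for all $k$. We proceed in three steps.

\medskip
(a) \emph{The conjugacies.} We construct $\G^{s'}$ circle diffeomorphisms $h_k$ and numbers $d_k$ such that $\psi_k(\xi)=h_k(\ell_k\xi)/d_k$ satisfies
\begin{equation}\label{eq:ind}
e^{-Y_k}\le d_k\le1,\qquad|D\psi_k-1|'_{\xi,1}\le\tfrac1{10}\quad\text{for }|\xi|\le1 .
\end{equation}
Note that \eqref{eq:ind} implies $(\psi_k-\id)^\sharp_\xi(t)\le t/10$ for $t\le1$. We start with $d_1=1/4$ and any $h_1$ such that $h_1(\ell_1\xi)=\xi/4$ for $|\xi|\le1$.

Given $h_k$, we apply Lemma~\ref{le:step} with
$$Y=Y_{k+1},\quad p=p_{n_{k+1}},\quad q=q_{n_{k+1}},\quad Q=q\ell_k,\quad\lambda=\frac{\ell_{k+1}}{\ell_k},\quad R(\xi)=\xi+\frac\alpha{\ell_k}.$$
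The hypotheses hold. Indeed, $\lambda\le\alpha_{n_{k+1}}\le e^{-Y}$ and $q|\delta|=\lambda/64$, while \eqref{eq:cf} and \eqref{eq:chain} give
\begin{equation}\label{eq:Q}
32\le Q\le64J(n_k,n_{k+1})\le64Y^se^{-sKY_k}.
\end{equation}
We put $\varphi_k(\theta)=\ell_k\varphi(\theta/\ell_k)$ and $h_{k+1}=h_k\circ\varphi_k$. Then $h_{k+1}(\ell_{k+1}\xi)=d_kW(\zeta(\xi))$ with $W=\psi_k\circ V$.

Let $t=t_1/Q$ and $\rho=e^{-Y/4}$, so that $\rho/t$ is small. The weight of Lemma~\ref{le:step} is at most $Qi^{s'-1}$. Hence, for the weight $(i^{s'-1})$ and $|x|\le\rho$, we have $(V-\id)^\sharp_x(t)\le\rho/Q$ and $W^\sharp_x(t)\le2t$. Consequently $|D^2W(x)|\le C/t$ and
$$(DW)^\sharp_x(\rho)\le2\sum_{r\ge1}(r+1)\,r^{s'-1}(\rho/t)^r\le C\rho/t .$$
By Lemma~\ref{le:step}(3), $|DW\circ\zeta-DW(0)|'_{\xi,1}\le C\rho/t$ for $|\xi|\le1$. Also $1/2\le DW(0)\le2$. With $d_{k+1}=d_ke^{-Y/2}DW(0)$ we have
$$D\psi_{k+1}=\frac{DW\circ\zeta}{DW(0)}\cdot e^{Y/2}D\zeta .$$
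Since $Y\ge e^{Y_k}$ is large, \eqref{eq:ind} holds for $k+1$.

\medskip
(b) \emph{Convergence in $\G^s$.} Let $f_k=h_k\circ R_\alpha\circ h_k^{-1}$ and $\eta_k=f_k^{-1}\circ f_{k+1}$. Modulo $\Z$, the map $\eta_k$ is the identity outside $h_k([-\ell_k/2,\ell_k/2])$. On this arc,
$$\eta_k(x)=d_k\,\bar\eta(x/d_k),\qquad\bar\eta=\psi_k\circ\eta\circ\psi_k^{-1}.$$
With $u=\eta-\id$, we can write
$$\bar\eta-\id=\Big(u\int_0^1D\psi_k\circ(\id+au)\,da\Big)\circ\psi_k^{-1}.$$
By \eqref{eq:ind} and Lemma~\ref{le:maj}, $|\bar\eta-\id|_{x,t_1/2}\le2e^{-Y/4}$ for the weight $(\mu_i)$ of Lemma~\ref{le:step}. Put $A=4/(t_1d_k)\le Ce^{Y_k}$. For the weight $(i^{s-1})$ we obtain
$$\|\eta_k-\id\|_1\le2d_ke^{-Y/4}\Big(1+\sum_{r\ge1}\frac{A^r\mu_1\cdots\mu_{r-1}}{2^r\,(r-1)!^{s-1}}\Big)\le Ce^{-Y/4}\prod_{i\ge1}\max\Big\{1,\frac{A\mu_i}{i^{s-1}}\Big\}.$$
For $a,\sigma>0$ one has $\prod_{i\ge1}\max\{1,ai^{-\sigma}\}\le\exp(\sigma a^{1/\sigma})$. So the logarithm of the last product is at most
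$$(s-1)\Big(\frac{AQ}Y\Big)^{1/(s-1)}+(s-s')A^{1/(s-s')}\le CYe^{-Y_k}+Ce^{(K-1)Y_k}\le CYe^{-Y_k},$$
where we used \eqref{eq:Q} and $Y\ge e^{KY_k}$. Therefore $\|\eta_k-\id\|_1\le e^{-Y_{k+1}/8}$, and the sum of these norms is at most $1/4$.

By Lemma~\ref{le:maj}(1), $\|\eta_1\circ\cdots\circ\eta_k-\id\|_{1/2}\le1/4$ for all $k$. In particular, the derivatives of these compositions lie in $[\frac12,\frac32]$. It follows that $f_{k+1}=f_1\circ\eta_1\circ\cdots\circ\eta_k$ converges uniformly to a $\G^s$ circle diffeomorphism $f$. By continuity, its rotation number is $\alpha$.

\medskip
(c) \emph{Singularity.} By Lemma~\ref{le:step}(2), $|\varphi_k-\id|\le2/q_{n_{k+1}}$. By \eqref{eq:cf}, for $j>k$ we have
\begin{equation}\label{eq:tail}
|h_k^{-1}\circ h_j-\id|\le\sum_{m>n_k}\frac2{q_m}\le16\beta_{n_k}.
\end{equation}
By Helly's theorem, a subsequence of $(h_j)$ converges pointwise to a nondecreasing map $h$, with $h(\theta+1)=h(\theta)+1$ and $f\circ h=h\circ R_\alpha$. A nondecreasing map which commutes with the translations in $\Z+\alpha\Z$ is a translation. Hence, by Denjoy's theorem, $h$ is a linearization of $f$. The invariant measure $\mu$ of $f$ is the image of the Lebesgue measure under $h$.

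We claim that
\begin{equation}\label{eq:dist}
Dh_k(\theta')\le C\,Dh_k(\theta)\qquad\text{if }|\theta-\theta'|\le4\beta_{n_k},
\end{equation}
where $C$ may depend on $f_1$ but not on $k$. Indeed, there is $0\le j<q_{n_k+1}$ such that $\theta-j\alpha$ and $\theta'-j\alpha$ lie in $[-\ell_k,\ell_k]$ modulo $\Z$. On this arc $Dh_k$ has distortion at most $11/9$. The first $j$ rotated copies of an interval of length $4\beta_{n_k}$ cover each point of the circle at most five times, and the total variation of $\log Df_k$ is bounded by (b). The claim follows from $Dh_k(x+j\alpha)=Df_k^j(h_k(x))\,Dh_k(x)$.

Let again $q=q_{n_{k+1}}$ and $Y=Y_{k+1}$, and consider the following subsets of $\R/\Z$:
$$I_k=\{\theta:\dist(q\theta,\Z)\le e^{-Y/8}\},\qquad I'_k=\{\theta:\dist(q\theta,\Z)\le2e^{-Y/8}\}.$$
Outside $I_k$ we have $D\varphi_k\le e^{-Y/4}$, and everywhere $|\varphi_k-\id|\le2/q\le4\beta_{n_k}$. By \eqref{eq:dist}, $Dh_{k+1}\le Ce^{-Y/4}Dh_k$ outside $I_k$. Thus $h_{k+1}(I_k)$ has Lebesgue measure at least $1-Ce^{-Y/4}$. Since $16\beta_{n_{k+1}}\le16e^{-Y}/q\le e^{-Y/8}/q$, inequality \eqref{eq:tail} gives $h(I'_k)\supset h_{k+1}(I_k)$. Therefore the Lebesgue measure of $h(I'_k)$ tends to $1$, while $\mu(h(I'_k))=4e^{-Y/8}$ tends to $0$. Hence $\mu$ is singular.\qed

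\appendix

\section{Proof of Lemma~\ref{le:maj}}\label{ap:maj}

Since the weight is nondecreasing, $N_aN_b\le N_{a+b}$. Let $c_r(\phi)$ denote the $r$th Taylor coefficient of $\phi$ at the relevant point.

(1) We have
$$c_r(\phi\circ\psi)=\sum_{j\ge1}c_j(\phi)\sum_{\substack{r_1+\cdots+r_j=r\\ r_i\ge1}}c_{r_1}(\psi)\cdots c_{r_j}(\psi),$$
and $N_{j-1}N_{r_1-1}\cdots N_{r_j-1}\le N_{r-1}$. Hence each coefficient of the series $(\phi\circ\psi)^\sharp_x$ is at most the corresponding coefficient of $\phi^\sharp_{\psi(x)}\circ\psi^\sharp_x$. For the second statement, write $\phi\circ\psi-\id=(\psi-\id)+(\phi-\id)\circ\psi$.

(2) This follows from $c_r(\phi\psi)=\sum_{a+b=r}c_a(\phi)c_b(\psi)$ and from $N_{a-1}N_{b-1}\le N_{r-1}$ for $a,b\ge1$.

(3) Let $u=\psi-\id$. Since $|Du(x)|<1$, the map $v=\psi^{-1}-\id$ is defined near $\psi(x)$, and $v=-u\circ(\id+v)$. Let $v_R$ be the truncation of the series $v^\sharp_{\psi(x)}$ at order $R$. The comparison of coefficients in (1) gives
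$$v_R(\tau)\le u^\sharp_x(\tau+v_R(\tau))\qquad\text{for }\tau\ge0 .$$
Let $\tau_*$ be the solution of $\tau_*+v_R(\tau_*)=t$. Then $v_R(\tau_*)\le\rho$, so $\tau_*\ge t-\rho$ and $v_R(t-\rho)\le\rho$. We conclude by letting $R\to\infty$.\qed

\end{document}
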